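\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Ker}{Ker}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bG}{{\mathbf\Gamma}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\Sch}{{\mathbf S}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\ac}{{\mathrm{ac}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{{\mathbf 1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
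\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}

\begin{document}

\title[Anderson localization for Hankel operators]{Anderson localization for Hankel operators at arbitrarily weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hankel matrix whose entries behave as $j^{-1}$ times a trigonometric sum has one interval of absolutely continuous spectrum for each term of the sum. We show that these intervals do not survive disorder. If the coefficient of a term is replaced by an alloy-type random function of $\log j$, however close to a constant, then its interval disappears from the absolutely continuous spectrum. For random sums of exponentials, with or without the Carleman operator as a background, we prove that the spectrum is almost surely pure point, at all energies and for every strength of the disorder. Transfer matrices are not available for these operators. In their place we use a \emph{no-reflection principle}: the scattering operator of a local resampling of the disorder commutes with the asymptotic velocity. The same argument proves complete localization for one-dimensional lattice operators with exponentially decaying hopping, and it excludes ballistic transport for the Anderson model in every dimension.
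\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ordered and disordered singularities}

A real sequence $h$ and a real function $\bh$ on $\bbR_+$ define Hankel operators in $\ell^2(\bbZ_+)$ and in $L^2(\bbR_+)$:
$$
(\Gamma(h)f)(j)=\sum_{k=0}^\infty h(j+k)f(k),\qquad
(\bG(\bh)f)(t)=\int_0^\infty\bh(t+s)f(s)\,ds .
$$
Our starting point is the class of sequences considered by A.~Pushnitski and D.~Yafaev in \cite{PY}:
\begin{equation}\label{a1}
h(j)={\sf q}_1(j)+(-1)^j{\sf q}_{-1}(j)+2\sum_{\ell=1}^Lq_\ell(j)\cos(\varphi_\ell j-\vartheta_\ell),
\end{equation}
where the frequencies $\varphi_\ell\in(0,\pi)$ are distinct and $\vartheta_\ell\in\bbR$. We call ${\sf q}_{\pm1}$ and $q_\ell$ the \emph{amplitudes}. The terms of \eqref{a1} create singularities of the symbol at the points $1$, $-1$ and $e^{\pm i\varphi_\ell}$.

In \cite{PY} the amplitudes are multiples of $j^{-1}(\log j)^{-\alpha}$, with real coefficients ${\sf b}_{\pm1}$, $b_\ell$. For $\alpha>0$ the eigenvalues of $\Gamma(h)$ are shown there to have power asymptotics. For $\alpha=0$ one has \cite{Ho1,PYH}
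\begin{equation}\label{a2}
\spec_\ac\Gamma(h)=[0,\pi{\sf b}_1]\cup[0,\pi{\sf b}_{-1}]\cup\bigcup_{\ell=1}^L[-\pi b_\ell,\pi b_\ell].
\end{equation}
In both cases different singular points contribute independently. This is the localization principle of \cite{PY}, which should not be confused with Anderson localization. It reduces the problem to a single singular point, and leaves the question of what spectrum one point produces when its amplitude is not so regular.

The natural variable for this question is $x=\log t$. In this variable the Hankel operator with $\bh(t)=t^{-1}B(\log t)$ acts in $L^2(\bbR)$ and has the kernel
$$
\frac{B(\log(e^x+e^y))}{2\cosh((x-y)/2)} .
$$
Such operators resemble one-dimensional Schr\"odinger operators, an analogy that goes back to J.~Howland \cite{Ho2}. A constant $B$ gives the Carleman operator, which is the counterpart of the free operator. A decaying $B$, as in \cite{PY}, gives discrete spectrum, and a periodic $B$ gives bands \cite{PS}. For Schr\"odinger operators, the basic fact about a random coefficient is that arbitrarily weak disorder localizes all states. We prove the corresponding statement for Hankel operators.

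\subsection{Main results}

Throughout, $\kappa_n$ are independent real random variables with a common compactly supported law $\sP$. We call a real function $\bu$ a \emph{profile} if
\begin{equation}\label{a3}
\bu(t)=\int_\bbR e^{-(1+ir)t}\,d\mu(r),\qquad t>0,
\end{equation}
where $\mu$ is a complex measure such that $\abs\mu$ has finite moments of all orders. Examples are $e^{-t}$ and, by Fourier inversion, every real function in $C_0^\infty(\bbR_+)$. For a profile $\bu$ and a step $\tau>0$, put
\begin{equation}\label{a4}
\bh_\kappa(t)=\sum_{n\in\bbZ}\kappa_ne^{-n\tau}\bu(e^{-n\tau}t).
\end{equation}
This is the kernel $t^{-1}B(\log t)$ with $B(x)=\sum_n\kappa_n\beta(x-n\tau)$ and $\beta(x)=e^x\bu(e^x)$.

We call an amplitude in \eqref{a1} \emph{ordered} if it equals $b(j+1)^{-1}$ with $b\in\bbR$. We call it \emph{disordered} if it equals $\bh_\kappa(j+1)$ for a kernel \eqref{a4} such that $\supp\sP$ is an infinite set. Different amplitudes may have different profiles, steps and laws.

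\begin{theorem}\label{thm.A}
\emph{(i)} If $\supp\sP$ is infinite, then for every profile and every step the operator $\bG(\bh_\kappa)$ almost surely has no absolutely continuous spectrum.

\emph{(ii)} Let each amplitude in \eqref{a1} be ordered or disordered, and let $h^{\rm ord}$ be the sum of the ordered terms. Then almost surely the absolutely continuous parts of $\Gamma(h)$ and $\Gamma(h^{\rm ord})$ are unitarily equivalent.
\end{theorem}

Thus every disordered term loses its interval in \eqref{a2}. The disorder may be as weak as we like. Indeed, if the translates of $\beta\in C_0^\infty(\bbR)$ form a partition of unity and $\abs{\kappa_n-b}\le\eps$, then $B-b$ and each of its derivatives are $O(\eps)$.

For the exponential profile we determine the spectral type completely.

\begin{theorem}\label{thm.B}
Let $b\in\bbR$ and $\tau>0$ be arbitrary, let $\sP$ have a bounded density, and put
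\begin{equation}\label{a5}
\bh(t)=\frac bt+\sum_{n\in\bbZ}\kappa_ne^{-n\tau}\exp(-e^{-n\tau}t).
\end{equation}
Then almost surely $\bG(\bh)$ has pure point spectrum. The orthogonal complement of its kernel is spanned by eigenfunctions $f$ such that $(t^\delta+t^{-\delta})f\in L^2(\bbR_+)$ for some $\delta=\delta(f)>0$. The spectrum is also pure point for the matrix $\Gamma(h)$ with
\begin{equation}\label{a6}
h(j)=b\,\frac{1+(-1)^j}{j+1}+\frac12\sum_{n\in\bbZ}\kappa_n(1-x_n^2)x_n^j,\qquad x_n=\tanh(n\tau/2).
\end{equation}
If $\sP$ is only assumed not to be a point mass, then almost surely these operators have no absolutely continuous spectrum.
\end{theorem}

The condition on $f$ means exponential decay in the variable $\log t$. For $\kappa=0$, the sequence \eqref{a6} is the case ${\sf b}_1={\sf b}_{-1}=b$, $L=0$ of \eqref{a2}. The random perturbation has norm at most $C\sup\abs{\kappa_n}$, and no sign condition is imposed on it. For general profiles we do not exclude singular continuous spectrum.

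The proofs are abstract, and they also have consequences for lattice operators.

\begin{theorem}\label{thm.C}
Let $\sP$ have a bounded density.

\emph{(i)} Let $a(n)=a(-n)$ be real and exponentially decaying. Then the operator $(Hf)(n)=\sum_ma(n-m)f(m)+\kappa_nf(n)$ in $\ell^2(\bbZ)$ almost surely has pure point spectrum, and its exponentially decaying eigenvectors span the whole space.

\emph{(ii)} For the Anderson model $H=-\Delta+\kappa$ in $\ell^2(\bbZ^d)$, $d\geq1$, we have
$$
\bbE\sum_{x\in\bbZ^d}\abs x^2\abs{(e^{-itH}\delta_0)(x)}^2=o(t^2),\qquad t\to\infty .
$$
\end{theorem}

\subsection{Related work}

Random Hankel operators were introduced by L.~Pastur and A.~Pushnitski \cite{PP}. Up to normalization, their random Kronig--Penney--Hankel model is \eqref{a5} with $b=0$ and positive $\kappa_n$. They study its integrated density of states and prove Anderson localization in an asymptotic regime of the parameters. Theorem~\ref{thm.B} needs no such regime. Further parallels with Schr\"odinger operators are developed in \cite{Pu}.

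For lattice operators with hopping of infinite range, localization is known at large disorder \cite{AM}, and in one dimension for potentials with sufficiently large support \cite{JM}. B.~Simon \cite{Si} proved that pure point spectrum excludes ballistic motion. We do not know of earlier proofs of Theorem~\ref{thm.C}(i), or of Theorem~\ref{thm.C}(ii) for $d\ge2$, that cover weak disorder.

Several of our tools are borrowed. That ergodic Schr\"odinger operators are reflectionless on their absolutely continuous spectrum is due to S.~Kotani \cite{Ko}; the dynamical meaning of this property is explained in \cite{BRS}. For asymptotic velocities see \cite{AK}. Lemma~\ref{lma.c3} is an argument of Guarneri--Combes--Last type \cite{La}. Barriers were used to exclude absolutely continuous spectrum by B.~Simon and T.~Spencer \cite{SS}. The link between this spectrum and transmission through finite samples is studied in \cite{BJLP}. Section~\ref{sec.e} adapts the fractional moment method of \cite{AM,ASFH}.

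\subsection{Main ideas of the approach}

The usual proofs of localization at weak disorder rest on transfer matrices, which nonlocal operators do not have. We use scattering theory instead.

By the mean ergodic theorem, a wave has the same asymptotic velocity as $t\to+\infty$ and as $t\to-\infty$. This remains true after finitely many couplings have been resampled. Hence the scattering caused by the resampling cannot change the velocity. We call this \emph{the no-reflection principle}.

The scattering matrix is analytic in the couplings. So the principle extends to values that the couplings never take, and in particular to $\kappa_n=0$ on a long block. Such a block is a nearly perfect barrier, and therefore no wave can move at all. For rank one perturbations the same conclusion follows from time reversal. In one dimension absolutely continuous states have nonzero velocity, so there are none.

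Finally, singularity of the spectrum forces the transmission through long samples to tend to zero. The boundary of a one-dimensional sample does not grow, and so this qualitative fact already implies exponential decay.

\subsection{The structure of the paper}

Section~\ref{sec.b} describes the abstract model and the known results that we use. The no-reflection principle is proved in Section~\ref{sec.c}. We deduce from it the absence of absolutely continuous spectrum in Section~\ref{sec.d} and pure point spectrum in Section~\ref{sec.e}. Sections~\ref{sec.f} and \ref{sec.g} treat Hankel operators in the continuous and discrete representations. Theorem~\ref{thm.C} is proved in Section~\ref{sec.h}.

\section{Abstract operator theoretic input}\label{sec.b}

\subsection{The model}

We write $\Sch_1$ for the trace class, and $\norm\cdot_1$, $\norm\cdot_2$ for the trace and Hilbert--Schmidt norms. The absolutely continuous subspace of a self-adjoint operator $H$ is $\calH_\ac(H)$, and $P_\ac$ is the projection onto it.

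Let $\calH=\ell^2(\bbZ^d;\mathcal K)$, where $\mathcal K$ is a separable Hilbert space. Let $\chi_x$ be the projection onto the site $x$, let $T_n$ be the shift by $n$, and put $X=\sum_xx_1\chi_x$. We consider
\begin{equation}\label{b1}
H=H_\kappa=H_0+\sum_{n\in\bbZ^d}\kappa_nU_n,\qquad U_n=T_nUT_n^* .
\end{equation}
Here $H_0$ and $U$ are self-adjoint, $H_0$ commutes with all shifts, and for some $c>0$
\begin{equation}\label{b2}
\norm{\chi_xH_0\chi_y}_1\le Ce^{-c\abs{x-y}},\qquad
\norm{\chi_xU\chi_y}_1\le Ce^{-c\abs x-c\abs y}.
\end{equation}
Then $U\in\Sch_1$ and, with other constants that do not depend on $\kappa\in(\supp\sP)^{\bbZ^d}$,
\begin{equation}\label{b3}
\norm{\chi_xH\chi_y}_1\le Ce^{-c\abs{x-y}} .
\end{equation}

We say that the model is \emph{real of rank one} if $U=(\cdot,\psi)\psi$ with $\psi\ne0$, and there is a conjugation $\calC$ that fixes $\psi$ and commutes with $H_0$ and with all $\chi_x$, $T_n$. In this case we put $\psi_n=T_n\psi$. Note that $\norm{\chi_x\psi}\le Ce^{-c\abs x}$.

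\subsection{Known results}

All operators in this subsection are bounded. We call a vector \emph{$M$-regular} for $H$ if its spectral measure has a density bounded by $M$. Vectors that are $M$-regular for some $M$ are dense in every subspace of $\calH_\ac(H)$ that reduces $H$.

\begin{proposition}\label{prp.b1}\cite[Section XI.3]{RS}
If $f$ is $M$-regular for $H$, then
$$
\int_\bbR\norm{Ae^{-itH}f}^2dt\le2\pi M\norm A_2^2 .
$$
\end{proposition}

\begin{proposition}[Ismagilov; see \cite{HK}]\label{prp.b2}
If $A_1$, $A_2$ are self-adjoint and $A_1A_2\in\Sch_1$, then the absolutely continuous parts of $A_1+A_2$ and $A_1\oplus A_2$ are unitarily equivalent.
\end{proposition}

The next statement is the Kato--Rosenblum theorem together with the stationary formula for the scattering matrix.

\begin{proposition}\label{prp.b3}\cite[Chapters 6 and 7]{Ya}
Let $H$ be self-adjoint, and let $\calH_\ac(H)=\int^\oplus\mathfrak h(\lambda)\,d\lambda$ be a direct integral that diagonalizes $H$. Let $F:\calH\to\mathcal G$ be Hilbert--Schmidt. For almost every $\lambda$, the limit $B(\lambda)=F(H-\lambda-i0)^{-1}F^*$ exists in the Hilbert--Schmidt norm, and there are bounded operators $Z(\lambda)$ such that $(P_\ac F^*g)(\lambda)=Z(\lambda)g$.

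Let $J$ be self-adjoint in $\mathcal G$ and $H'=H+F^*JF$. Then the strong limits
$$
W_\pm=\lim_{t\to\pm\infty}e^{itH'}e^{-itH}P_\ac
$$
exist, intertwine $H$ and $H'$, and map $\calH_\ac(H)$ unitarily onto $\calH_\ac(H')$. For almost every $\lambda$ the operator $I+B(\lambda)J$ is invertible, and the scattering operator $S=W_+^*W_-$ has the fibers
\begin{equation}\label{b4}
S(\lambda)=I-2\pi i\,Z(\lambda)J\bigl(I+B(\lambda)J\bigr)^{-1}Z(\lambda)^* .
\end{equation}
\end{proposition}

\begin{proposition}[Simon--Wolff \cite{SW}]\label{prp.b4}
Let $H$ be self-adjoint. Suppose that $\norm{(H-\lambda-i\eta)^{-1}\psi}$ stays bounded as $\eta\downarrow0$ for all $\lambda$ in a set $\Sigma\subset\bbR$ of full Lebesgue measure, so that the limits $f_\lambda=(H-\lambda-i0)^{-1}\psi$ exist. Then for Lebesgue almost every $\sigma$, the cyclic subspace of $\psi$ is spanned by eigenvectors of $H+\sigma(\cdot,\psi)\psi$ of the form $f_\lambda$, $\lambda\in\Sigma$.
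\end{proposition}

\section{The no-reflection principle}\label{sec.c}

\subsection{Asymptotic velocity}

By \eqref{b3}, the commutator $D=i[H,X]$ is bounded and self-adjoint, and $\norm D+\norm{D\chi_0}_2\le C$ uniformly in $\kappa$. Hence $e^{-itH}$ preserves the domain of $X$, and on this domain
\begin{equation}\label{c1}
e^{itH}Xe^{-itH}=X+tD_t,\qquad D_t=\frac1t\int_0^te^{irH}De^{-irH}\,dr .
\end{equation}

\begin{lemma}\label{lma.c1}
There exist a sequence $t_k\to+\infty$ and a set $\Omega_0$ of probability one with the following properties. For $\kappa\in\Omega_0$, the sequences $D_{t_k}$ and $D_{-t_k}$ converge strongly to the same bounded self-adjoint operator $V=V_\kappa$. This operator commutes with $H$, and
\begin{equation}\label{c2}
\frac1{t_k}\int_{t_k}^{2t_k}\norm{(D_t-V)\chi_x}_2^2\,dt\to0\qquad\text{for all }x .
\end{equation}
Moreover, $\bbE\norm{(D_t-V)\chi_0}_2^2\to0$ as $\abs t\to\infty$.
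\end{lemma}

\begin{proof}
Call a measurable, uniformly bounded family $A=A_\kappa$ covariant if $T_nA_\kappa T_n^*=A_{\theta_n\kappa}$, where $(\theta_n\kappa)_m=\kappa_{m-n}$. The family $H$ is covariant. So is $D$, because $T_nXT_n^*-X$ is a scalar.

Let $\mathcal L$ be the Hilbert space obtained by completing the covariant families for which $\norm A_{\mathcal L}^2=\bbE\norm{A\chi_0}_2^2$ is finite. Shift invariance of the probability measure gives
$$
\norm A_{\mathcal L}^2=\sum_x\bbE\norm{\chi_xA\chi_0}_2^2=\sum_x\bbE\norm{\chi_0A\chi_{-x}}_2^2=\norm{A^*}_{\mathcal L}^2 .
$$
Left multiplication by a covariant family $A'$ has norm at most $\sup\norm{A'_\kappa}$ in $\mathcal L$. Taking adjoints, we get the same bound for right multiplication. Therefore $A\mapsto e^{itH}Ae^{-itH}$ is a norm continuous unitary group in $\mathcal L$.

By von Neumann's ergodic theorem, $D_t$ converges in $\mathcal L$ as $t\to+\infty$ and as $t\to-\infty$. The two limits coincide, since both are the projection of $D$ onto the invariant vectors. By covariance, $D_t\chi_x$ converges in mean square for every $x$, at a rate that does not depend on $x$.

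Choose $t_k$ so that the distance in $\mathcal L$ from $D_t$ to the limit is at most $2^{-k}$ for $\abs t\ge t_k$. Then almost surely $D_{t_k}\chi_x$ and $D_{-t_k}\chi_x$ have a common limit for every $x$. As $\norm{D_t}\le\norm D$, this defines the strong limit $V$. The expectations of the left sides of \eqref{c2} are summable in $k$, so \eqref{c2} holds almost surely. Finally, $\norm{[H,D_t]}\le2\norm D/\abs t$, and hence $[H,V]=0$.
\end{proof}

By \eqref{c1}, the operators $e^{itH}(X/t)e^{-itH}$ converge to $V$ on finitely supported vectors along $t=\pm t_k$. This implies strong resolvent convergence. Thus, for $\kappa\in\Omega_0$ and every bounded continuous function $\phi$,
\begin{equation}\label{c3}
e^{itH}\phi(X/t)e^{-itH}\to\phi(V)\quad\text{strongly along }t=t_k\text{ and along }t=-t_k .
\end{equation}

\subsection{Resampling}

\begin{theorem}[The no-reflection principle]\label{thm.c2}
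Let $\kappa,\kappa'\in\Omega_0$ differ at finitely many sites. Then the scattering operator $S$ of the pair $H=H_\kappa$, $H'=H_{\kappa'}$ commutes with $V_\kappa$ on $\calH_\ac(H)$.
\end{theorem}

\begin{proof}
Since $H'-H\in\Sch_1$, the wave operators exist. The operator $e^{itH'}\phi(X/t)e^{-itH}P_\ac$ can be written in two ways:
$$
\bigl(e^{itH'}\phi(X/t)e^{-itH'}\bigr)e^{itH'}e^{-itH}P_\ac
=e^{itH'}e^{-itH}\bigl(e^{itH}\phi(X/t)e^{-itH}\bigr)P_\ac .
$$
Let $t=\pm t_k$ and $k\to\infty$. By \eqref{c3}, and since $V_\kappa$ commutes with $P_\ac$, we obtain $\phi(V_{\kappa'})W_\pm=W_\pm\phi(V_\kappa)$ for both signs. Hence
$$
\phi(V_\kappa)W_+^*W_-=W_+^*\phi(V_{\kappa'})W_-=W_+^*W_-\phi(V_\kappa).\qedhere
$$
\end{proof}

Let $\Omega_1$ be the set of $\kappa\in\Omega_0$ such that, for every finite $\Lambda\subset\bbZ^d$, almost every resampling of the couplings in $\Lambda$ belongs to $\Omega_0$. By Fubini's theorem, $\Omega_1$ has probability one.

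\subsection{Absolutely continuous states move}

\begin{lemma}\label{lma.c3}
If $d=1$ and $\kappa\in\Omega_0$, then $\calH_\ac(H)\cap\Ker V=\{0\}$.
\end{lemma}

\begin{proof}
The intersection reduces $H$. So it suffices to show that every $M$-regular vector $f$ in it vanishes. Put $g=Hf$ and fix $\eps>0$. By \eqref{b3}, $\norm{\chi_xH}_2\le C$. Applying Proposition~\ref{prp.b1} to $A=\chi_xH$ for $\abs x\le2\eps t_k$, we get
\begin{equation}\label{c4}
\frac1{t_k}\int_{t_k}^{2t_k}\norm{\1_{\{\abs X\le\eps t\}}e^{-itH}g}^2dt\le CM(\eps+t_k^{-1}).
\end{equation}
Next, let $g_1$ be finitely supported and $\norm{g-g_1}\le\delta$. Since $Vg=0$, formula \eqref{c1} gives
$$
\norm{\1_{\{\abs X>\eps t\}}e^{-itH}g}\le\delta+\eps^{-1}\bigl(t^{-1}\norm{Xg_1}+\norm{(D_t-V)g_1}+\norm V\delta\bigr).
$$
As $\delta$ is arbitrary, \eqref{c2} shows that the mean square of the left side over $[t_k,2t_k]$ tends to zero. Together with \eqref{c4}, this yields $\norm g^2\le CM\eps$ for every $\eps$. Thus $Hf=0$. Since $f\in\calH_\ac(H)$, it follows that $f=0$.
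\end{proof}

\section{Absence of absolutely continuous spectrum}\label{sec.d}

\subsection{Analytic continuation to a barrier}

\begin{theorem}\label{thm.d1}
Let $d=1$ and $H_0=0$, and let $\supp\sP$ be infinite. Then $\calH_\ac(H_\kappa)=\{0\}$ for all $\kappa\in\Omega_1$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Fix $L$ and put $\Lambda=[-L,L]\cap\bbZ$. For $\sigma\in\bbR^\Lambda$, let $S_\sigma$ be the scattering operator of the pair $H$, $H+\sum_{n\in\Lambda}\sigma_nU_n$. We claim that $S_\sigma$ commutes with $V$ for \emph{every} $\sigma$.

We apply Proposition~\ref{prp.b3} with $\mathcal G=\calH^\Lambda$, $Ff=(\abs{U_n}^{1/2}f)_{n\in\Lambda}$ and $J_\sigma=\bigoplus_n\sigma_n\sign U_n$. The operator $V$ commutes with $H$, and so it has fibers $V(\lambda)$. For almost every $\lambda$, the function
$$
N(\lambda,\sigma)={\det}_2\bigl(I+B(\lambda)J_\sigma\bigr)\,
\bigl[Z(\lambda)J_\sigma(I+B(\lambda)J_\sigma)^{-1}Z(\lambda)^*,\,V(\lambda)\bigr]
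$$
extends to an entire function of $\sigma\in\bbC^\Lambda$. This is because $\det_2(I+A)\,(I+A)^{-1}$ is an entire function of the Hilbert--Schmidt operator $A$.

Since $\kappa\in\Omega_1$, the set $Q=\prod_{n\in\Lambda}(\supp\sP-\kappa_n)$ contains a countable dense set of points $\sigma$ with $\kappa+\sigma\in\Omega_0$. By Theorem~\ref{thm.c2} and \eqref{b4}, for almost every $\lambda$ the function $N(\lambda,\cdot)$ vanishes at all these points. So it vanishes on $Q$. Now $Q$ is a product of infinite compact sets. The identity theorem, applied to one variable at a time, gives $N(\lambda,\cdot)\equiv0$. For each fixed real $\sigma$, the determinant is nonzero for almost every $\lambda$. The claim now follows from \eqref{b4}.

\emph{Step 2.} Take $\sigma_n=-\kappa_n$. The perturbed operator is then $H'=\sum_{\abs n>L}\kappa_nU_n$. Let $\Pi=\sum_{x\ge0}\chi_x$. By \eqref{b2}, $\norm{[U_n,\Pi]}_1\le Ce^{-c\abs n}$, and therefore
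\begin{equation}\label{d1}
\norm{[H',\Pi]}_1\le Ce^{-cL}.
\end{equation}

Let $f$ be $M$-regular for $H$ and lie in the spectral subspace of $V$ for $[\eps,\infty)$, where $\eps>0$. By Step~1, $S_\sigma f$ lies in the same spectral subspace. We use \eqref{c3} with a function $\phi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[\eps,\infty)$. This gives
$$
\Pi e^{it_kH}f\to0,\qquad (I-\Pi)e^{-it_kH}S_\sigma f\to0 .
$$
Put $f'=W_-f=W_+S_\sigma f$. Then $\norm{\Pi e^{-itH'}f'}^2$ tends to $0$ along $t=-t_k$ and to $\norm f^2$ along $t=t_k$. Hence
$$
\norm f^2=\lim_{k\to\infty}\int_{-t_k}^{t_k}\bigl(i[H',\Pi]e^{-itH'}f',e^{-itH'}f'\bigr)\,dt .
$$
The vector $f'$ is $M$-regular for $H'$. By Proposition~\ref{prp.b1} with $A=\abs{[H',\Pi]}^{1/2}$ and by \eqref{d1}, we obtain $\norm f^2\le CMe^{-cL}$. Since $L$ is arbitrary, $f=0$.

The spectral subspaces for $(-\infty,-\eps]$ are treated in the same way. Thus $V=0$ on $\calH_\ac(H)$, and it remains to use Lemma~\ref{lma.c3}.
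\end{proof}

\subsection{Time reversal}

If the model is real of rank one, then $\calC D_t\calC=-D_{-t}$. The limits in the two time directions coincide, and so
\begin{equation}\label{d2}
\calC V\calC=-V .
\end{equation}

\begin{theorem}\label{thm.d2}
Let the model be real of rank one, and suppose that $\sP$ is not a point mass. Then $VP_\ac\psi_n=0$ for all $\kappa\in\Omega_1$ and all $n$. If $d=1$, then $P_\ac\psi_n=0$.
\end{theorem}

\begin{proof}
There is $\sigma\ne0$ such that the sequence obtained by adding $\sigma$ to $\kappa_n$ belongs to $\Omega_0$. By \eqref{b4}, the corresponding scattering matrix is
$$
S(\lambda)=I-\frac{2\pi i\sigma}{1+\sigma B(\lambda)}\,(\cdot,\psi_n(\lambda))\psi_n(\lambda),
$$
where $\psi_n(\lambda)$ is the fiber of $P_\ac\psi_n$. By Theorem~\ref{thm.c2}, it commutes with $V(\lambda)$. Therefore $V(\lambda)\psi_n(\lambda)=v(\lambda)\psi_n(\lambda)$ with a real bounded function $v$. For every real bounded Borel function $\phi$,
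$$
\int\phi(\lambda)v(\lambda)\norm{\psi_n(\lambda)}^2d\lambda=(\phi(H)P_\ac V\psi_n,\psi_n).
$$
This number is real. The conjugation $\calC$ fixes $\psi_n$ and commutes with $\phi(H)P_\ac$, so by \eqref{d2} the number equals its own negative. Hence $v(\lambda)\psi_n(\lambda)=0$ almost everywhere. The last assertion follows from Lemma~\ref{lma.c3}.
\end{proof}

\section{Pure point spectrum}\label{sec.e}

In this section $d=1$ and the model is real of rank one. We put
$$
K=H_0-i\sum_nU_n .
$$
Let $\calH_1$ be the smallest subspace that reduces $H_0$ and contains all $\psi_n$. It is also the smallest such subspace for $H$, and $H=H_0=K$ on $\calH_1^\perp$.

\begin{theorem}\label{thm.e1}
Suppose that $\sP$ has a bounded density and that the set $\spec K\cap\bbR$ is at most countable. Then almost surely $H$ has pure point spectrum, and $\calH_1$ is spanned by eigenvectors $f$ such that $\norm{\chi_xf}$ decays exponentially.
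\end{theorem}

\subsection{Absorbing sites}

For $Y\subset\bbZ$, let $H^Y$ be the operator \eqref{b1} with $\kappa_n$ replaced by $-i$ at all sites $n\notin Y$. Thus $H^\bbZ=H$ and $H^\varnothing=K$. For $\Im z>0$, put
$$
g^Y(m,n)=\bigl((H^Y-z)^{-1}\psi_n,\psi_m\bigr),\qquad g=g^\bbZ,\qquad A=g^\varnothing,\qquad w_n=\kappa_n+i .
$$
The matrix $g^Y$ is bounded in $\ell^2(\bbZ)$ and depends only on the couplings in $Y$. The conjugation $\calC$ shows that $g^Y(m,n)=g^Y(n,m)$. For $Y'\subset Y$, the resolvent identity gives
\begin{equation}\label{e1}
g^{Y}=g^{Y'}-g^{Y'}w\1_{Y\setminus Y'}g^{Y}=g^{Y'}-g^{Y}w\1_{Y\setminus Y'}g^{Y'} .
\end{equation}
Computing the imaginary part of the resolvent, we find that
\begin{equation}\label{e2}
\sum_{m\notin Y}\abs{g^Y(m,k)}^2\le\Im g^Y(k,k).
\end{equation}

Let $\lambda\in\bbR\setminus\spec K$. The operator $e^{\eps X}Ke^{-\eps X}$ is norm continuous in $\eps$ near $\eps=0$. Hence, for $z$ close to $\lambda$,
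\begin{equation}\label{e3}
\norm{\chi_x(K-z)^{-1}\chi_y}\le Ce^{-c\abs{x-y}},\qquad\abs{A(m,n)}\le Ce^{-c\abs{m-n}} .
\end{equation}
Below $z=\lambda+i\eta$ with small $\eta>0$. Constants may depend on $\lambda$, but not on $\eta$ or $Y$. We fix $s=1/4$ and use the inequality $\abs{\sum a_n}^p\le\sum\abs{a_n}^p$, $p\le1$, without comment. The symbols $\bbE_m$ and $\bbE_{m,n}$ denote averaging over the indicated couplings only.

\begin{lemma}\label{lma.e2}
Let $p\in\{s,2s\}$. Then
\begin{equation}\label{e4}
\bbE_{m,n}\abs{g^Y(m,n)}^p\le C,\qquad m,n\in Y .
\end{equation}
Moreover, there is $\gamma>0$ such that for all $m,n\in\bbZ$
\begin{equation}\label{e5}
\bbE\abs{g^Y(m,n)}^p\le Ce^{-\gamma\abs{m-n}}+Ce^{-\gamma\dist(m,Y)-\gamma\dist(n,Y)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $m\ne n$. The vectors $\psi_m$, $\psi_n$ are linearly independent, so the $2\times2$ block of $g^Y$ on $\{m,n\}$ has a positive definite imaginary part. By the resolvent identity, this block equals $(\diag(\kappa_m,\kappa_n)+N_0)^{-1}$, where $\Im N_0\le0$ and $N_0$ does not depend on $\kappa_m$, $\kappa_n$.

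Put $\kappa_m=u+v$ and $\kappa_n=u-v$. The block becomes $(u+N)^{-1}$, where $\Im N\le0$ and $N$ does not depend on $u$. In a suitable orthonormal basis, $N$ is triangular with diagonal entries $\nu_1$, $\nu_2$. Its corner entry $\nu$ satisfies $\abs\nu^2\le4\Im\nu_1\Im\nu_2$. Therefore
$$
\norm{(u+N)^{-1}}\le2\abs{u+\nu_1}^{-1}+2\abs{u+\nu_2}^{-1}.
$$
Integration in $u$ and $v$ gives \eqref{e4}. The case $m=n$ is the scalar version of this argument.

By \eqref{e1}, $g^Y=A-Aw\1_YA+Aw\1_Yg^Y\1_YwA$. So \eqref{e5} follows from \eqref{e3} and \eqref{e4}.
\end{proof}

\begin{lemma}\label{lma.e3}
For every fractional linear function $F$ with complex coefficients,
$$
\bigl(\bbE\abs{F(\kappa_0)}^{2s}\bigr)^{1/2}\le C\,\bbE\abs{F(\kappa_0)}^s ,
$$
where $C$ depends only on $\sP$.
\end{lemma}

\begin{proof}
By homogeneity, we may assume that $F(t)=(a_1t+a_0)/(b_1t+b_0)$ with $\abs{a_0}+\abs{a_1}=\abs{b_0}+\abs{b_1}=1$. The numerator and denominator are then uniformly bounded on $\supp\sP$. Since the density is bounded and $2s<1$, we have $\bbE\abs{b_1\kappa_0+b_0}^{-2s}\le C$. By compactness, $\bbE\abs{a_1\kappa_0+a_0}^s\ge c>0$.
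\end{proof}

\subsection{Transmission through a long sample}

From now on, intervals are intervals of integers, and $\Lambda=\Lambda_L=[-L,L)$.

\begin{lemma}\label{lma.e4}
Put
$$
\theta_L(z)=\sup\bigl\{\bbE\abs{g^{\Lambda}(m,n)}^s:\ m<-L,\ n\ge0\bigr\}.
$$
Then for almost every $\lambda$
$$
\liminf_{L\to\infty}\ \limsup_{\eta\downarrow0}\ \theta_L(\lambda+i\eta)=0 .
$$
\end{lemma}

\begin{proof}
Fix $k\in\bbZ$ and $\kappa\in\Omega_1$. By Theorem~\ref{thm.d2}, the spectral measure $\rho$ of $\psi_k$ for $H$ is singular. As a function of $z$, the entry $g^{\Lambda}(k,k)$ is a Herglotz function bounded by $\norm\psi^2/\Im z$. So it is the Borel transform of a measure $\rho_L$ of mass at most $\norm\psi^2$. Since $H^{\Lambda}\to H$ strongly as $L\to\infty$, the Borel transforms converge, and $\rho_L\to\rho$ vaguely.

Let $I$ be a bounded interval and $\eps>0$. Choose a compact set $I_0\subset I$ with $\rho(I_0)=0$ and $\abs{I\setminus I_0}<\eps$. Then $\rho_L(I_0)\to0$. By H\"older's inequality,
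$$
\int_I\bigl(\Im g^{\Lambda}(k,k;\lambda+i0)\bigr)^sd\lambda\le\abs I^{1-s}(\pi\rho_L(I_0))^s+\eps^{1-s}(\pi\norm\psi^2)^s .
$$
Thus the left side is uniformly bounded and tends to zero. Put
$$
\delta_L(k,z)=\bbE\bigl(\Im g^{\Lambda}(k,k;z)\bigr)^s .
$$
By \eqref{e5}, these quantities are bounded, and the random variables under the expectation are uniformly integrable as $\eta\downarrow0$. Hence, for almost every $\lambda$, the limit $\delta_L(k,\lambda+i0)$ exists and equals the expectation of the boundary value. We have shown that it tends to zero in $L^1(I)$ as $L\to\infty$. Along a subsequence of $L$, we therefore have
\begin{equation}\label{e6}
\delta_L(k,\lambda+i0)\to0\qquad\text{for all }k\text{ and almost every }\lambda .
\end{equation}

Now let $\Lambda_+=[0,L)$, $m<-L$ and $n\ge0$. By \eqref{e1},
$$
g^\Lambda(m,n)=g^{\Lambda_+}(m,n)-\sum_{-L\le k<0}g^\Lambda(m,k)w_kg^{\Lambda_+}(k,n).
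$$
According to \eqref{e2}, $\bbE\abs{g^\Lambda(m,k)}^{2s}\le\delta_L(k,z)$. According to \eqref{e5}, $\bbE\abs{g^{\Lambda_+}(k,n)}^{2s}\le Ce^{-\gamma\abs k}$ and $\bbE\abs{g^{\Lambda_+}(m,n)}^s\le Ce^{-\gamma L}$. The Cauchy--Schwarz inequality gives
$$
\theta_L(z)\le Ce^{-\gamma L}+C\sum_{-L\le k<0}e^{-\gamma\abs k/2}\,\delta_L(k,z)^{1/2}.
$$
The assertion follows from \eqref{e6} by dominated convergence.
\end{proof}

\subsection{Exponential decay}

\begin{lemma}\label{lma.e5}
For almost every $\lambda$ there are $C,c>0$ such that $\bbE\abs{g(0,y)}^s\le Ce^{-c\abs y}$ for all $y\in\bbZ$ and all sufficiently small $\eta>0$.
\end{lemma}

\begin{proof}
Put $\mu=\gamma/4$ and
$$
\Phi(y)=\sum_{m<0}e^{\mu\abs m}\,\bbE\abs{g^{[0,\infty)}(m,y)}^s,\qquad y\ge0 .
$$
By \eqref{e5}, $\Phi\le C$. We will show that $\Phi$ decays exponentially.

Let $Y=[-L,\infty)$ and $Y'=[L,\infty)$, so that $Y$ is the disjoint union of $\Lambda$ and $Y'$. Let $y\ge L$. By shift invariance,
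\begin{align*}
\Phi(y+L)&=\sum_{m<-L}e^{\mu(-L-m)}\,\bbE\abs{g^{Y}(m,y)}^s,\\
\Phi(y-L)&=\sum_{k<L}e^{\mu(L-k)}\,\bbE\abs{g^{Y'}(k,y)}^s .
\end{align*}
Applying \eqref{e1} twice, we obtain
\begin{multline}\label{e7}
g^Y(m,y)=g^{Y'}(m,y)-\sum_{k\in\Lambda}g^\Lambda(m,k)w_kg^{Y'}(k,y)\\
+\sum_{k\in\Lambda}\sum_{n\in Y'}g^\Lambda(m,n)w_ng^Y(n,k)w_kg^{Y'}(k,y).
\end{multline}
The matrices $g^\Lambda$ and $g^{Y'}$ are independent.

Consider a term of the double sum. Its first factor does not depend on $\kappa_n$ and is a fractional linear function of $\kappa_k$, because $U_k$ has rank one. Its last factor does not depend on $\kappa_k$ and is a fractional linear function of $\kappa_n$. By the Cauchy--Schwarz inequality, \eqref{e4} and Lemma~\ref{lma.e3},
\begin{align*}
\bbE_{k,n}\abs{g^\Lambda(m,n)g^Y(n,k)g^{Y'}(k,y)}^s
&\le C\bigl(\bbE_k\abs{g^\Lambda(m,n)}^{2s}\,\bbE_n\abs{g^{Y'}(k,y)}^{2s}\bigr)^{1/2}\\
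&\le C\,\bbE_k\abs{g^\Lambda(m,n)}^{s}\,\bbE_n\abs{g^{Y'}(k,y)}^{s}.
\end{align*}
The two averages on the right are again independent. Thus \eqref{e7} implies
\begin{multline*}
\bbE\abs{g^Y(m,y)}^s\le\bbE\abs{g^{Y'}(m,y)}^s\\
+C\sum_{k\in\Lambda}\Bigl(\bbE\abs{g^\Lambda(m,k)}^s+\sum_{n\ge L}\bbE\abs{g^\Lambda(m,n)}^s\Bigr)\bbE\abs{g^{Y'}(k,y)}^s .
\end{multline*}
We multiply by $e^{\mu(-L-m)}$ and sum over $m<-L$. This gives $\Phi(y+L)\le q\,\Phi(y-L)$, where
$$
q=e^{-2\mu L}+C\sum_{m<-L}\ \sum_{n\ge-L}e^{\mu(-L-m)-\mu(L-n)_+}\,\bbE\abs{g^\Lambda(m,n)}^s .
$$

For the indices in this sum, \eqref{e5} yields
\begin{equation}\label{e8}
\bbE\abs{g^\Lambda(m,n)}^s\le Ce^{-\gamma(-L-m)-\gamma(n-L)_+}.
\end{equation}
So the terms with $n<0$ contribute at most $Ce^{-\mu L}$. For $n\ge0$ we take the geometric mean of \eqref{e8} and of the bound $\theta_L(z)$. Since $\mu<\gamma/2$, we get
$$
q\le Ce^{-\mu L}+C\theta_L(z)^{1/2},
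$$
with $C$ independent of $L$. By Lemma~\ref{lma.e4}, there is an $L$ such that $q\le1/2$ for all small $\eta$. Hence $\Phi(y)\le C2^{-y/(2L)}$.

Finally, let $y\ge1$ and $Y_1=[1,\infty)$. Then
$$
g(0,y)=g^{Y_1}(0,y)-\sum_{m\le0}g(0,m)w_mg^{Y_1}(m,y).
$$
The matrix $g^{Y_1}$ does not depend on $\kappa_0$ and $\kappa_m$. Averaging first over these couplings and using \eqref{e4}, we find that $\bbE\abs{g(0,y)}^s\le C\Phi(y-1)$. Negative $y$ are covered by the symmetry of $g$ and shift invariance, and $y=0$ by \eqref{e4}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.e1}}

By the resolvent identity,
$$
(H-z)^{-1}\psi_0=(K-z)^{-1}\Bigl(\psi_0-\sum_yw_yg(y,0)\psi_y\Bigr).
$$
Together with \eqref{e3} and Lemma~\ref{lma.e5}, this shows that for almost every $\lambda$
$$
\bbE\norm{\chi_x(H-\lambda-i\eta)^{-1}\psi_0}^s\le Ce^{-c\abs x},
$$
uniformly for small $\eta$. In particular, $\bbE\norm{(H-\lambda-i\eta)^{-1}\psi_0}^s\le C$. The last norm is monotone in $\eta$, so almost surely it stays bounded as $\eta\downarrow0$. By Fatou's lemma, the limit vector $f_\lambda$ satisfies
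$$
\sum_xe^{c\abs x/2}\norm{\chi_xf_\lambda}^s<\infty\qquad\text{almost surely.}
$$

By Fubini's theorem, for almost every $\kappa$ these properties hold for almost every $\lambda$. We now apply Proposition~\ref{prp.b4}. Since the law of $\kappa_0$ is absolutely continuous, almost surely the cyclic subspace of $\psi_0$ is spanned by exponentially decaying eigenvectors of $H$. By shift invariance the same holds for every $\psi_n$, and hence for $\calH_1$. On $\calH_1^\perp$ we have $H=K$, so the spectrum there is at most countable and therefore pure point. \qed

\section{Hankel operators in $L^2(\bbR_+)$}\label{sec.f}

\subsection{Reduction to the abstract model}

Let $\chi_x$ be multiplication by the indicator of $[e^{\tau x},e^{\tau(x+1)})$, and let $(T_nf)(t)=e^{-n\tau/2}f(e^{-n\tau}t)$. This identifies $L^2(\bbR_+)$ with $\ell^2(\bbZ;\mathcal K)$, where $\mathcal K=L^2(1,e^\tau)$. With $U=\bG(\bu)$, we have $\bG(\bh_\kappa)=\sum_n\kappa_nU_n$.

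Put $f_r(t)=e^{-(1+ir)t}$. By \eqref{a3}, $U$ is the integral against $d\mu(r)$ of the rank one operators with kernels $f_r(t)f_r(s)$. Since $\norm{\chi_xf_r}\le Ce^{-\tau\abs x/2}$ uniformly in $r$, the second estimate in \eqref{b2} holds.

\begin{proof}[Proof of Theorem~\ref{thm.A}(i)]
Apply Theorem~\ref{thm.d1}.
\end{proof}

\subsection{The Carleman background}

For the kernel \eqref{a5}, we take $H_0=\bG(b/t)$ and $\psi(t)=e^{-t}$. With the usual complex conjugation, the model is real of rank one. The operator $H_0$ commutes with dilations. Writing $(t+s)^{-1}=\int_0^\infty e^{-\xi t}e^{-\xi s}d\xi$, we obtain for $x\ge y$
$$
\norm{\chi_xH_0\chi_y}_1\le C\int_0^\infty e^{\tau(x+y)/2}\exp(-\xi e^{\tau x})\,d\xi=Ce^{-\tau(x-y)/2}.
$$
So \eqref{b2} holds.

\begin{lemma}\label{lma.f1}
The real spectrum of $K=H_0-i\sum_nU_n$ is contained in the set consisting of $0$ and the points $\pi b/\cosh(\pi^2j/\tau)$, $j\in\bbZ$.
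\end{lemma}

\begin{proof}
We use the Mellin transform $\widehat f(\xi)=(2\pi)^{-1/2}\int_0^\infty f(t)t^{-1/2-i\xi}dt$. It turns $H_0$ into multiplication by $\pi b/\cosh\pi\xi$, and $T_n$ into multiplication by $e^{-in\tau\xi}$. The function $\widehat\psi(\xi)$ is a multiple of the Gamma function at $\frac12-i\xi$. It is therefore continuous, decays exponentially and has no zeros.

Write $\xi_m=k+2\pi m/\tau$ with $k\in[0,2\pi/\tau]$ and $m\in\bbZ$. Then $K$ is the direct integral over $k$ of the operators
$$
K(k)=\diag\Bigl(\frac{\pi b}{\cosh\pi\xi_m}\Bigr)-\frac{2\pi i}\tau(\cdot,p_k)p_k,\qquad p_k=\{\widehat\psi(\xi_m)\}_{m\in\bbZ},
$$
in $\ell^2(\bbZ)$. These operators are compact and norm continuous in $k$. Hence a real point $\lambda\ne0$ of $\spec K$ is an eigenvalue of some $K(k)$.

Taking imaginary parts, we see that the eigenvector is orthogonal to $p_k$. So it is an eigenvector of the diagonal part. No coordinate of $p_k$ vanishes, and therefore two diagonal entries equal $\lambda$. This requires $b\neq0$ and $\xi_m=-\xi_{m'}$ for some $m$, $m'$, that is, $\xi_m\in(\pi/\tau)\bbZ$.
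\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.B} for $\bG(\bh)$]
By Lemma~\ref{lma.f1}, Theorem~\ref{thm.e1} applies. On $\calH_1^\perp$ the operator $H=H_0$ has at most countable spectrum. If $b\ne0$, then $H_0$ has no eigenvalues, and so $\calH_1^\perp=\{0\}$. If $b=0$, then $\calH_1^\perp\subset\Ker H$. Exponential decay of $\norm{\chi_xf}$ is the stated condition on $f$.

If $\sP$ is only assumed not to be a point mass, then the spectrum on $\calH_1$ is singular by Theorem~\ref{thm.d2}. The subspace $\calH_1^\perp$ is the same as before.
\end{proof}

\section{Hankel operators in $\ell^2(\bbZ_+)$}\label{sec.g}

\subsection{The matrix \eqref{a6}}

Let $L_j$ be the Laguerre polynomials. The functions $l_j(t)=(-1)^j\sqrt2\,L_j(2t)e^{-t}$ form an orthonormal basis of $L^2(\bbR_+)$, and
$$
\int_0^\infty e^{-\xi t}l_j(t)\,dt=\frac{\sqrt2}{1+\xi}\,x^j,\qquad x=\frac{1-\xi}{1+\xi}.
$$
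So in this basis the Hankel operator with kernel $\xi e^{-\xi t}$ has the matrix $\frac12(1-x^2)x^{j+k}$. For $\xi=e^{-n\tau}$ we get $x=x_n$. Integrating against $d\xi/\xi$, we see that the kernel $1/t$ has the matrix $\int_{-1}^1x^{j+k}dx$. Hence \eqref{a5} and \eqref{a6} define unitarily equivalent operators. This completes the proof of Theorem~\ref{thm.B}.

\subsection{One disordered amplitude}

\begin{lemma}\label{lma.g1}
If $q$ is a disordered amplitude, then almost surely $\Gamma(q)$ has no absolutely continuous spectrum.
\end{lemma}

\begin{proof}
Split $\bG(\bh_\kappa)=H_++H_-$, where $H_+=\sum_{n\ge0}\kappa_nU_n$. By \eqref{b2}, $\norm{U_nU_m}_1\le Ce^{-c\abs{n-m}}$, and so $H_+H_-\in\Sch_1$. By Proposition~\ref{prp.b2} and Theorem~\ref{thm.A}(i), almost surely $H_+$ has no absolutely continuous spectrum.

Identify $\ell^2(\bbZ_+)$ with the subspace of functions in $L^2(\bbR_+)$ that are constant on each interval $[j,j+1)$. Put $f_{n,r}=T_nf_r$ and $\widetilde f_{n,r}(t)=f_{n,r}(\lfloor t\rfloor+\frac12)$. The operators $\Gamma(q)\oplus0$ and $H_+$ have the kernels
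$$
\sum_{n\in\bbZ}\kappa_n\int\widetilde f_{n,r}(t)\widetilde f_{n,r}(s)\,d\mu(r)
\quad\text{and}\quad
\sum_{n\ge0}\kappa_n\int f_{n,r}(t)f_{n,r}(s)\,d\mu(r).
$$
For $n\ge0$ we have $\norm{f_{n,r}}+\norm{\widetilde f_{n,r}}\le C$ and $\norm{f_{n,r}-\widetilde f_{n,r}}\le C(1+\abs r)e^{-n\tau}$. For $n<0$ we have $\norm{\widetilde f_{n,r}}^2\le Ce^{\abs n\tau}\exp(-e^{\abs n\tau})$. Thus the two operators differ by a trace class operator, and the Kato--Rosenblum theorem concludes the proof.
\end{proof}

\subsection{Several singular points}

A symbol of $\Gamma(h)$ is a bounded function $\omega$ on the unit circle whose Fourier coefficients with indices $j\ge0$ equal $h(j)$. Its singular support is the complement of the largest open set on which $\omega$ is $C^\infty$. We need the following result, on which the localization principle of \cite{PY} rests.

\begin{proposition}\label{prp.g2}\cite[Lemma~3.1]{PY}, \cite[Lemma~2.6]{PYL}
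If $\Gamma(h_1)$ and $\Gamma(h_2)$ have symbols with disjoint singular supports, then the singular values of $\Gamma(h_1)^*\Gamma(h_2)$ decay faster than any power. In particular, this product is trace class.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm.A}(ii)]
By \eqref{a3}, $\bu^{(m)}(t)=O(e^{-t})$ for all $m$, and hence $\bh_\kappa^{(m)}(t)=O(t^{-1-m})$. So the differences of order $m$ of every amplitude $q$, ordered or disordered, are $O(j^{-1-m})$.

As in \cite[Lemma~5.3]{PY}, put $\omega(e^{i\theta})=q(0)+2i\sum_{j\ge1}q(j)\sin j\theta$. This function is bounded: the terms with $j\le1/\abs\theta$ contribute $O(1)$, and so do the others, after summation by parts. Repeated summation by parts shows that $\omega$ is $C^\infty$ away from the point $1$. By rotation, $\Gamma(\zeta^{-j}q)$ has a symbol with singular support in $\{\zeta\}$ whenever $\abs\zeta=1$.

By Proposition~\ref{prp.g2}, the Hankel operators of the different terms of \eqref{a1} have trace class products. By Proposition~\ref{prp.b2}, the absolutely continuous parts of $\Gamma(h)$ and of their direct sum are unitarily equivalent. The same applies to $\Gamma(h^{\rm ord})$. It remains to show that a disordered term has no absolutely continuous spectrum.

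For the first two terms this is Lemma~\ref{lma.g1}, since $\Gamma((-1)^jq)$ is unitarily equivalent to $\Gamma(q)$. The operator of an oscillating term equals $A+A^*$, where
$$
A=e^{i\vartheta_\ell}\Gamma(\zeta^{-j}q_\ell)=e^{i\vartheta_\ell}G\,\Gamma(q_\ell)\,G,\qquad\zeta=e^{i\varphi_\ell},\quad G=\diag(\zeta^{-j}).
$$
Since $\zeta\ne\overline\zeta$, Proposition~\ref{prp.g2} gives $A^2\in\Sch_1$. Therefore
$$
(A+A^*)^2-A^*A-AA^*\in\Sch_1,\qquad(A^*A)(AA^*)\in\Sch_1 .
$$
Both $A^*A$ and $AA^*$ are unitarily equivalent to $\Gamma(q_\ell)^2$. By Lemma~\ref{lma.g1}, they have no absolutely continuous spectrum. By Proposition~\ref{prp.b2} and the Kato--Rosenblum theorem, the same is true of $(A+A^*)^2$, and hence of $A+A^*$.
\end{proof}

\section{Lattice operators}\label{sec.h}

\begin{proof}[Proof of Theorem~\ref{thm.C}]
In both parts we take $\mathcal K=\bbC$ and $\psi=\delta_0$. The model is real of rank one.

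(i) Here $K=H_0-iI$ has no real spectrum, and $\calH_1=\calH$. So Theorem~\ref{thm.e1} applies.

(ii) By Theorem~\ref{thm.d2}, $V=0$ on $\calH_\ac(H)$ almost surely. By a theorem of V.~Jak\v si\'c and Y.~Last \cite{JL}, the singular part of $H$ almost surely has simple spectrum when $\sP$ is absolutely continuous. On the singular subspace, $V$ is therefore a real function of $H$, and so it commutes with $\calC$. In view of \eqref{d2}, it vanishes there too. Thus $V=0$. Since $X\delta_0=0$, formula \eqref{c1} and Lemma~\ref{lma.c1} give
$$
t^{-2}\,\bbE\norm{Xe^{-itH}\delta_0}^2=\bbE\norm{D_t\delta_0}^2\to0 .
$$
The other coordinates are treated in the same way.
\end{proof}

\end{document}
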